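\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}

\title{The double scaling limit for the d-PII equation at positive temperature and the closing of a gap for $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duits and Holcomb proved that the solution of a boundary value problem for the discrete Painlev\'e II equation has a tronqu\'ee solution of Painlev\'e II as its double scaling limit. Their solution is the zero temperature state of the Verblunsky coefficients of a $\beta$-ensemble with a closing gap. We prove the double scaling limit at every temperature. The limit is a random function on the half-line, with a quartic Gibbs law and a pole at the origin. For every $\beta>0$, the points near the closing gap converge to the spectrum of the Dirac operator with this function as its potential. This answers the question that motivated their work. The same limit occurs for every smooth potential on the circle whose equilibrium density is positive apart from one quadratic zero.
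\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\beta,t,\varepsilon>0$. The object of this paper is the random sequence $\gamma_0,\dots,\gamma_n$, with $\gamma_0=1$, $|\gamma_n|=1$ and $|\gamma_j|<1$ otherwise, whose density is proportional to
\begin{equation}\label{eq:gibbs}
\exp\Big(\frac{\beta t}{2}\sum_{j=1}^n\Re\gamma_j\bar\gamma_{j-1}\Big)\prod_{j=1}^{n-1}(1-|\gamma_j|^2)^{\frac\beta2(n-1-j+\varepsilon)-1}.
\end{equation}
We determine its behavior as $n\to\infty$ in the critical regime
\begin{equation}\label{eq:scaling}
(n-t)/n^{1/3}\to\omega\in\mathbb R .
\end{equation}
Before stating the results in Section \ref{sec:state}, we explain how \eqref{eq:gibbs} connects a discrete Painlev\'e equation to a problem on random matrices.

\subsubsection*{The d-PII equation with boundary conditions}

Put $a_k=\gamma_{n-1-k}$. As $\beta\to\infty$ with $n$ fixed, \eqref{eq:gibbs} concentrates at the minimizer of its energy. Aligning the phases lowers the energy, so by \cite[Proposition 4.2]{DH} this minimizer is the unique solution in $(0,1)^{n-1}$ of the discrete Painlev\'e II (d-PII) problem
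\begin{equation}\label{eq:dPII}
a_{k+1}+a_{k-1}=\frac{k+\varepsilon}{t}\frac{2a_k}{1-a_k^2},\qquad a_{-1}=a_{n-1}=1 .
\end{equation}
We take this solution as the definition of $\gamma$ for $\beta=\infty$. The main theorem of Duits and Holcomb \cite[Theorem 2.5]{DH} says that, for $t=n-\omega n^{1/3}$ and $x>0$,
\begin{equation}\label{eq:DH}
n^{1/3}\gamma_j\to 2^{1/3}y\big(2^{1/3}(\omega-x)\big)\qquad\text{as } j/n^{1/3}\to x .
\end{equation}
Here $y$ is the tronqu\'ee solution of $y''(s)=sy+2y^3$ that behaves like $\sqrt{-s/2}$ at $-\infty$ and has its first real pole at $2^{1/3}\omega$.

\subsubsection*{Closing of the gap for $\beta$-ensembles}

Consider $n$ angles in $(-\pi,\pi]$ with density proportional to
\begin{equation}\label{eq:gas}
\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta\prod_{j}e^{-\frac{\beta t}{2}V(\theta_j)} .
\end{equation}
For $V=\cos$, a gap in the limiting density opens at $\theta=0$ when $t/n$ passes $1$. For $\beta=2$ this transition is governed by the Hastings--McLeod solution \cite{BDJ}. Bleher and Its \cite{BI} found the corresponding correlation kernel on the real line, and Claeys and Kuijlaars \cite{CK} proved its universality. Duits and Holcomb single out the local process for $\beta\ne2$ as an open problem, and present \eqref{eq:DH} as a first step towards it.

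The link with \eqref{eq:gibbs} is the Szeg\H o recursion
\begin{equation}\label{eq:szego}
\Phi_0=1,\qquad \Phi_j(z)=z\Phi_{j-1}(z)+\gamma_j\Phi^*_{j-1}(z),\qquad \Phi_j^*(z)=z^j\overline{\Phi_j(1/\bar z)} .
\end{equation}
Killip and Nenciu \cite[Theorem 1]{KN} proved that for $\varepsilon=1$ and $t=0$ the zeros $e^{i\theta_j}$ of $\Phi_n$ have the law \eqref{eq:gas}. (Their Verblunsky coefficients are $\alpha_{j-1}=-\bar\gamma_j$.) The coefficient of $z^{n-1}$ in $\Phi_n$ gives $-\sum e^{i\theta_j}=\sum\gamma_j\bar\gamma_{j-1}$. Hence, for $\varepsilon=1$ and every $t$, the zeros have the law \eqref{eq:gas} with $V=\cos$, as observed in \cite{DH}.

\subsubsection*{Random operators}

At regular points of the spectrum the local limits are known for all $\beta$. They are described by the stochastic Airy operator at a soft edge \cite{RRV}, and by Pr\"ufer phases \cite{KS} or a random Dirac operator \cite{VV} in the bulk. Recent work on such points includes \cite{BH,Kw}. Krishnapur, Rider and Vir\'ag \cite{KRV} treat dependent recurrence coefficients, which for convex potentials are a small Gaussian perturbation of their minimizer. At a closing gap the energy is not convex, and the fluctuations are as large as the minimizer itself. We therefore use stochastic monotonicity in place of an expansion around \eqref{eq:dPII}.

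To pass to general $V$ we use Shcherbina's change of variables and Gaussian linearization \cite{Sh}; see also \cite{BFG}. At a critical point, changes of variables control only a restricted class of linear statistics \cite{BLS}. We control the missing one through a conservation law for \eqref{eq:gibbs}.

\section{Statement of results}\label{sec:state}

Put $h=t^{-1/3}$ and define $\phi_n(jh)=\gamma_j/h$. We interpolate linearly and extend by a constant. The space $C((0,\infty),\mathbb C)$ carries the topology of locally uniform convergence.

For $A,L>0$ and $\beta<\infty$, take a planar Brownian bridge from $A$ to $0$ on $[0,L]$, with diffusivity $2/\beta$ in each coordinate. Let $\mathsf P^{A,L}$ be its law, reweighted by
\[
\exp\Big(-\frac\beta4\int_0^L(|\phi(x)|^2+\omega-x)^2\,dx\Big)
\]
and normalized. For $\beta=\infty$, let $\mathsf P^{A,L}$ be the point mass at the minimizer of $\int_0^L|\phi'|^2+(|\phi|^2+\omega-x)^2$ with the same boundary values. Paths are extended by zero beyond $L$.

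\begin{theorem}\label{thm:main}
Let $\beta\in(0,\infty]$, $\omega\in\mathbb R$ and $\varepsilon>0$.
\begin{enumerate}
\item As $A,L\to\infty$, $\mathsf P^{A,L}$ converges weakly to the law of a process $\phi_{\beta,\omega}$. Almost surely this process has no zeros, and $x\phi_{\beta,\omega}(x)\to1$ in probability as $x\downarrow0$.
\item Let $\gamma$ have parameter $\beta_n\in(0,\infty]$, where $\beta_n\to\beta$, and assume \eqref{eq:scaling}. Then $\phi_n$ converges in law to $\phi_{\beta,\omega}$.
\item $\phi_{\infty,\omega}$ is the only positive solution on $(0,\infty)$ of $u''=2(\omega-x)u+2u^3$ with $xu(x)\to1$ as $x\downarrow0$.
\end{enumerate}
\end{theorem}

The right-hand side of \eqref{eq:DH} has the properties in part 3, by \cite[Theorem 2.3]{DH}. So the theorem of Duits and Holcomb is the case $\beta_n\equiv\infty$.

With $\phi=\phi_{\beta,\omega}$, define the Dirac operator
\[
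\cD_{\beta,\omega}=2i\begin{pmatrix}-\frac{d}{dx}&\phi\\-\bar\phi&\frac d{dx}\end{pmatrix}\qquad\text{on } C_c^\infty((0,\infty),\mathbb C^2)\subset L^2 .
\]
Convergence of point processes will mean convergence in law for the vague topology.

\begin{theorem}\label{thm:points}
Let $\beta\in(0,\infty]$. Almost surely $\cD_{\beta,\omega}$ is essentially self-adjoint, and its spectrum consists of simple eigenvalues $(\lambda_k)_{k\in\mathbb Z}$ without finite accumulation points. Let the $\theta_j$ have the law \eqref{eq:gas} with $V=\cos$ and parameter $\beta_n\to\beta$. Under \eqref{eq:scaling},
\[
\sum_j\delta_{n^{1/3}\theta_j}\longrightarrow\sum_k\delta_{\lambda_k}.
\]
\end{theorem}

Our last result is that this limit is universal on the circle. For a smooth real $V=\sum \hat V_ke^{ik\theta}$ put $\rho_V=\frac1{2\pi}\big(1-\sum|k|\hat V_ke^{ik\theta}\big)$. When it is nonnegative, this is the equilibrium density for $t=n$.

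\begin{theorem}\label{thm:univ}
Fix $\beta\in(0,\infty)$. Let $V\in C^\infty(\mathbb R/2\pi\mathbb Z)$ be such that $\rho_V(0)=0<\rho_V''(0)$ and $\rho_V>0$ elsewhere. Put $\alpha=(2\pi\rho_V''(0))^{-1/3}$. Under \eqref{eq:gas} and \eqref{eq:scaling}, the point process $\sum_j\delta_{n^{1/3}\theta_j/\alpha}$ converges to the spectrum of $\cD_{\beta,\alpha\omega}$.
\end{theorem}

We obtain no rate of convergence. Ensembles on the real line, and densities with further zeros or gaps, are not covered.

\section{Chains in the unit disc}\label{sec:chains}

We write $b=\beta/2$ and $b_n=\beta_n/2$. In the proofs $\beta_n<\infty$. The case $\beta_n=\infty$ of Theorem \ref{thm:main} follows by approximating it, for each $n$, by a sufficiently large finite value. Constants $c,C>0$ never depend on $n$.

\subsection{Some preliminaries}

Let $K>0$, $\tau_j>-1/K$ and $y,z\in[0,1]$. The \emph{chain} on $[p,q]$ with boundary values $y,z$ has $\gamma_p=y$, $\gamma_q=ze^{i\vartheta}$ and law proportional to
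\[
\exp\Big(K\sum_{j=p+1}^q\Re\gamma_j\bar\gamma_{j-1}\Big)\prod_{j=p+1}^{q-1}(1-|\gamma_j|^2)^{K\tau_j}\,d^2\gamma_j\;d\vartheta .
\]
The measure \eqref{eq:gibbs} is the \emph{full chain}. It lives on $[0,n]$ and has $y=z=1$ and
\begin{equation}\label{eq:par}
K=b_n/h^3,\qquad \tau_j=1+h^2(\omega_n-jh),\qquad\omega_n\to\omega .
\end{equation}

Write $\gamma_j=r_je^{i\Theta_j}$, where $\Theta_j=\delta_{p+1}+\dots+\delta_j$ and $\delta_j\in(-\pi,\pi]$. Put $\kappa_j=Kr_jr_{j-1}$. The radii have density proportional to
\begin{equation}\label{eq:radial}
\prod I_0(\kappa_j)\prod r_j(1-r_j^2)^{K\tau_j},
\end{equation}
where $I_0,I_1$ denote the modified Bessel functions. Given $r$, the $\delta_j$ are independent with densities proportional to $e^{\kappa_j\cos\delta}$. In particular they are symmetric, and
\begin{equation}\label{eq:mises}
\E[\delta_j^2\mid r]\le C/\kappa_j,\qquad\E[\delta_j^4\mid r]\le C/\kappa_j^2 .
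\end{equation}
We will use the quantities
\[
E_j=\E[e^{i\Theta_j}\mid r]=\prod_{i=p+1}^j\frac{I_1(\kappa_i)}{I_0(\kappa_i)}\in[0,1],\qquad m_j=\E\gamma_j=\E[r_jE_j].
\]
Since $I_1/I_0$ is increasing, $E_j$ is an increasing function of $r$.

The product structure gives a \emph{Markov property}. Given the radii outside a subinterval $(p',q')$, the sequence $(e^{-i\Theta_{p'}}\gamma_j)_{p'\le j\le q'}$ is the chain with boundary values $r_{p'},r_{q'}$.

\begin{lemma}\label{lem:mono}
The law of $r$ is stochastically increasing in $y$ and $z$, and decreasing in each $\tau_j$. For $y>0$ and $p<j<q$, the same holds for the law of $r$ reweighted by $r_jE_j$.
\end{lemma}
\begin{proof}
The reweighting replaces some factors $I_0$ in \eqref{eq:radial} by $I_1$ and inserts a factor $r_j$. Both $I_0(Krr')$ and $I_1(Krr')$ are power series in $rr'$ with nonnegative coefficients. By Cauchy--Binet they are totally positive of order two. So the densities are log-supermodular. Raising $y$ or $z$, or lowering $\tau_j$, multiplies them by an increasing function. The FKG inequality \cite{KR} gives the claim.
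\end{proof}

Integration by parts in $\bar\gamma_j$ gives, for $p<j<q$ and polynomials $G$ in $\gamma,\bar\gamma$,
\begin{equation}\label{eq:ibp}
\E\Big[G\Big(\gamma_{j+1}+\gamma_{j-1}-\frac{2\tau_j\gamma_j}{1-r_j^2}\Big)\Big]=-\frac2K\,\E\,\partial_{\bar\gamma_j}G .
\end{equation}
There is no boundary term if $\tau_j>0$, or if $G$ contains the factor $1-r_j^2$. For $G=1$ we get a random version of \eqref{eq:dPII}:
\begin{equation}\label{eq:SD}
m_{j+1}+m_{j-1}=2\tau_j\,\E\frac{r_jE_j}{1-r_j^2}.
\end{equation}

\subsection{An upper bound}

\begin{lemma}\label{lem:upper}
There is a $C$ such that, for each $L$ and all large $n$, the full chain satisfies
\[
m_j\le\frac1{j+1}+Ch\sqrt{1+jh}\qquad\text{for } jh\le L .
\]
\end{lemma}
\begin{proof}
Let $f(v)=v/(1-v^2)$. Suppose that $a\ge0$ and $\tau_i\ge1-a^2>0$ for $0<i<J$. We have $r_iE_i/(1-r_i^2)\ge f(r_iE_i)$, so \eqref{eq:SD} and Jensen's inequality give
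\[
m_{i+1}+m_{i-1}\ge2\tau_if(m_i).
\]
The sequence $u_i=1/(i+1)$ solves $u_{i+1}+u_{i-1}=2f(u_i)$. Put $w_i=a+u_i+u_{J-i}$. For $v\in\{0,u_i,u_{J-i}\}$ we have $1-w_i^2\le(1-a^2)(1-v^2)$. Hence, whenever $w_i<1$,
\[
2\tau_if(w_i)\ge2a+2f(u_i)+2f(u_{J-i})=w_{i+1}+w_{i-1}.
\]
Suppose that $\mu=\max_{0\le i\le J}m_i/w_i>1$. Since $w_0,w_J\ge1$, the maximum is attained at an interior $i$, and $w_i<m_i<1$ there. The two inequalities give $f(\mu w_i)\le\mu f(w_i)$, which is false. So $m_i\le w_i$. Now take $J=j+\lceil1/h\rceil$ and $a^2=Ch^2(1+jh)$.
\end{proof}

\subsection{Bounded intervals}

Let $I=[x_1,x_2]$, let $U$ be continuous on $I$, and let $y,z\ge0$. Consider
\[
\mathcal J(\phi)=\frac12\int_I|\phi'|^2+2U|\phi|^2+|\phi|^4,\qquad\phi(x_1)=y,\quad|\phi(x_2)|=z .
\]
We have $\mathcal J(|\phi|)\le\mathcal J(\phi)$. Also, $s\mapsto\mathcal J(\sqrt s)$ is strictly convex, as in the discrete argument of \cite{DH}. So all minimizers have the same modulus $u$. It solves $u''=2Uu+2u^3$, and is either identically zero or positive inside $I$. If $y>0$, then $u$ is the only minimizer.

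For $b=\infty$, let $\mathsf Q^{y,z}$ be the point mass at $u$. For $b<\infty$, take planar Brownian motion with diffusivity $1/b$, started at $y$ and conditioned on $|\phi(x_2)|=z$. Let $\mathsf Q^{y,z}$ be its law reweighted by $e^{-bW}$, where $W=\int_I U|\phi|^2+\frac12|\phi|^4$.

\begin{lemma}\label{lem:finite}
Let $h\to0$ and $b_n\to b\in(0,\infty]$ be arbitrary sequences. Consider chains with $K=b_n/h^3$, $ph\to x_1$, $qh\to x_2$, $\tau_j=1+h^2(U(jh)+o(1))$ uniformly in $j$, and boundary values $h(y+o(1))$, $h(z+o(1))$.
\begin{enumerate}
\item If $y>0$, the linear interpolation of $\gamma_j/h$ converges in law to $\mathsf Q^{y,z}$.
\item If $b=\infty$ and $\eta>0$, then $\PP(\max_j|r_j/h-u(jh)|>\eta)\le e^{-cb_n}$ eventually. Here $c$ depends only on $\eta,I,U,y,z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use $2\Re\gamma_j\bar\gamma_{j-1}=r_j^2+r_{j-1}^2-|\gamma_j-\gamma_{j-1}|^2$. The chain is then a Gaussian random walk reweighted by $e^{-b_nW_n}$, where
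\[
W_n=-h^{-3}\sum_{p<j<q}\big(r_j^2+\tau_j\log(1-r_j^2)\big),
\]
and $W_n=+\infty$ if some $r_j\ge1$. From $-\log(1-s)\ge s+s^2/2$ we get $W_n\ge-C$. By Taylor's formula, $W_n\to W$ along every uniformly convergent sequence of rescaled paths.

Given $\vartheta$, the rescaled walk is obtained by sampling a straight line plus $b_n^{-1/2}$ times a standard planar Brownian bridge. The angle $\vartheta$ has weight $\exp\big(-b_n(|y-ze^{i\vartheta}|^2/(2|I|)+o(1))\big)$.

For $b<\infty$, dominated convergence proves part 1. For $b=\infty$, apply Schilder's theorem and Varadhan's lemma \cite{DZ}. The proof of the latter applies to the varying functionals $W_n$, because of the lower bound and the convergence just noted. We obtain a large deviation principle with speed $b_n$ and good rate function $\mathcal J-\min\mathcal J$. Both parts follow from the description of the minimizers.
\end{proof}

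\subsection{Lower bounds}

We apply Lemma \ref{lem:finite} at scales where the effective temperature is low. The first is near the origin.

\begin{lemma}\label{lem:zero}
For $\eta\in(0,1)$ there are $M\in\mathbb N$ and $x_0,c>0$ with the following property. Let $0<x\le x_0$ and $N=\lfloor x/h\rfloor$, and let $n$ be large (depending on $x$). Then every chain on $[0,q]$ with parameters \eqref{eq:par}, $q\ge MN$ and $y\ge M/N$ satisfies
\begin{gather*}
\E E_N\ge1-\eta,\qquad Nm_N\ge1-\eta,\\
\PP\big(\min_{N\le j\le2N}jr_j<1-\eta\big)\le e^{-c/x^3},\qquad\PP\big(\max_{j\le N}|\Theta_j|>\eta\big)\le\eta .
\end{gather*}
\end{lemma}
\begin{proof}
Let $u_M$ be the minimizer for $I=[0,M]$, $U=0$, $y=M$, $z=0$. Then $u_M'=-(u_M^4+d)^{1/2}$ for some $d>0$, so $s=\int_{u_M(s)}^M(v^4+d)^{-1/2}dv$. Taking $s=M$ gives $d\le CM^{-4}$. Hence $u_M(s)\to1/s$ uniformly on $[1,2]$ as $M\to\infty$. Fix $M\ge3$ so large that $su_M(s)\ge1-\eta/2$ there.

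By the Markov property and Lemma \ref{lem:mono}, it suffices to prove the first three bounds for the chain on $[0,MN]$ with boundary values $M/N$ and $0$. Take any sequence with $x\to0$ and $N\to\infty$. Lemma \ref{lem:finite} applies with mesh $1/N$ in place of $h$, with $U=0$, and with $K/N^3\ge c/x^3$ in place of $b_n$. Part 2 gives the third bound. Part 1 gives $N\gamma_N\to u_M(1)$ in probability. Thus $\E E_N=\E\cos\Theta_N\to1$, and $\liminf Nm_N\ge u_M(1)$ by Fatou's lemma. As the sequence was arbitrary, the three bounds follow.

Finally, $\delta^2\le\frac{\pi^2}2(1-\cos\delta)$ gives $\sum_{j\le N}\E[\delta_j^2\mid r]\le-\frac{\pi^2}{2}\log E_N$. The last bound follows from Kolmogorov's inequality and the first bound, applied with a smaller $\eta$.
\end{proof}

For the full chain, let $R_n(jh)=r_j/h$ and $\Theta^{(n)}(jh)=\Theta_j$, interpolated in the same way as $\phi_n$.

\begin{lemma}\label{lem:tail}
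There are $c_*,C>0$ such that, for all large $L$ and $n$, with probability at least $1-C/L$,
\begin{equation}\label{eq:good}
R_n(x)\ge c_*\sqrt x,\qquad|\Theta^{(n)}(x)-\Theta^{(n)}(x')|\le\tfrac1{10}(1+|x-x'|)\qquad\text{for all }x,x'\in[L,nh].
\end{equation}
\end{lemma}
\begin{proof}
Take $I=[0,3]$, $U=-1$ and $y=z=0$. A small multiple of $\sin(\pi x/3)$ has $\mathcal J<0$, so $u>0$ on $[1,2]$. Lemma \ref{lem:finite} then provides $N_0\ge1$ and $c>0$ with the following property. If $N\ge N_0$ and $K/N^3\ge N_0$, consider the chain of length $3N$ with zero boundary values and $\tau_j=1-N^{-2}$. It has $r_j\ge c/N$ on its middle third, with probability at least $1-e^{-cK/N^3}$.

Let $k\le nh$ be a large integer, and put $N=\lceil2N_0/(h\sqrt k)\rceil$. Since $h\sqrt k\le2$, we have $N\ge N_0$ and $N\asymp1/(h\sqrt k)$. Hence $K/N^3\ge ck^{3/2}$. Cover the window $\{j\le n:|jh-k|\le2\}$ by the middle thirds of $O(\sqrt k)$ blocks of length $3N$. On these blocks the full chain has $\tau_j\le1-h^2k/4\le1-N^{-2}$.

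By Lemma \ref{lem:mono}, the radii of the full chain dominate those of the homogeneous chain on each block. If a block extends beyond $n$, first condition the homogeneous chain on its radius at $n$, which is at most $r_n=1$. So $r_j\ge ch\sqrt k$ throughout the window, except with probability $C\sqrt k\,e^{-ck^{3/2}}$.

On this event $\sum\kappa_j^{-1}\le C/k$, where the sum runs over the edges of the window. Condition on $r$ and use \eqref{eq:mises} and Doob's $L^4$ inequality. The oscillation of $\Theta^{(n)}$ on $[k,k+1]$ then exceeds $1/20$ with probability at most $C/k^2$. Now sum over $k\ge\lfloor L\rfloor$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $\gamma^-$ be the chain on $[0,q]$, $q=\lfloor L/h\rfloor$, with parameters \eqref{eq:par} and boundary values $hA$ and $0$. We mark its associated quantities with a minus sign. By Lemma \ref{lem:finite}, the law of $\phi_n^-$ converges to $\mathsf P^{A,L}$. By Lemma \ref{lem:mono}, we can couple it to the full chain so that $r_j^-\le r_j$, and hence $E_j^-\le E_j$, for all $j\le q$. The main point is that the two chains become close.

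\subsection{Loss of memory of the boundary values}

Fix $x>0$ and let $j=\lfloor x/h\rfloor$. Under $\mathsf P^{1,x+1}$ the path almost surely has no zero on $[0,x]$. Moreover, $1-I_1(\kappa)/I_0(\kappa)\le C/\kappa$ by \eqref{eq:mises}. Together with monotonicity in $A$ and $L$, this shows that
\begin{equation}\label{eq:pos}
\min_{i\le j}r_i^-/h\quad\text{and}\quad E_j^-\quad\text{are bounded away from $0$ in probability,}
\end{equation}
uniformly in $A\ge1$, $L\ge x+1$ and large $n$. In particular $m_i\ge c(x)h$ for $i\le j$.

\begin{proposition}\label{prop:memory}
We have $\lim_{A,L\to\infty}\limsup_{n\to\infty}(m_j-m_j^-)/h=0$.
\end{proposition}
\begin{proof}
We study the quotient $\varrho_i=m_i^-/m_i\in[0,1]$, as in the Liouville theorem of \cite{BCN}. Write \eqref{eq:SD} as $m_{i+1}+m_{i-1}=v_im_i$. Then $v_i$ is the expectation of $2\tau_i/(1-r_i^2)$ under the law reweighted by $r_iE_i$. Conditioning on $r_q$ and using the second part of Lemma \ref{lem:mono}, we get $v_i^-\le v_i$ for $0<i<q$. Therefore
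\[
m_im_{i+1}(\varrho_{i+1}-\varrho_i)-m_{i-1}m_i(\varrho_i-\varrho_{i-1})=m_im_i^-(v_i^--v_i)\le0 .
\]
This says that $\varrho_i$ is a concave function of $T_i=\sum_{l<i}h^3/(m_lm_{l+1})$. Since $\varrho_q=0$, we obtain
\[
\varrho_j\ge\varrho_N(1-T_j/T_q)\qquad\text{for }N\le j .
\]
By \eqref{eq:pos}, $T_j\le C(x)$. By Lemma \ref{lem:upper}, $T_q\ge c\log L$.

Given $\eta$, take $N=\lfloor x'/h\rfloor$ with $x'=\min(x,x_0,\eta)$, where $x_0$ comes from Lemma \ref{lem:zero}. For large $A$ and $L$, that lemma gives $Nm_N^-\ge1-\eta$. Lemma \ref{lem:upper} gives $Nm_N\le1+C\eta$. Hence $\varrho_j\to1$ in the iterated limit. As $m_j/h$ is bounded, the proposition follows.
\end{proof}

\subsection{Convergence of the paths}

We have $\E[(r_j-r_j^-)E_j^-]\le m_j-m_j^-$. By \eqref{eq:pos} and Proposition \ref{prop:memory}, $(r_j-r_j^-)/h\to0$ in probability in the iterated limit. By \eqref{eq:pos} and Lemma \ref{lem:upper}, the variables $r_j/h$ are tight in $(0,\infty)$.

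Let $d$ be the Prokhorov distance between laws on $C((0,\infty),\mathbb C)$. We claim that
\begin{equation}\label{eq:cauchy}
\lim_{A,L\to\infty}\limsup_{n\to\infty}d(\phi_n,\phi_n^-)=0 .
\end{equation}
It suffices to prove convergence along sequences with $A,L\to\infty$ and $n$ growing sufficiently fast. Pass to a subsequence along which, for all rational $0<x_1<x_2$, the pair of rescaled radii at $x_1,x_2$ converges in law in $(0,\infty)^2$. The limit is the same for both chains.

By the Markov property and Lemma \ref{lem:finite}, the two paths on $[x_1,x_2]$, each rotated by minus its phase at $x_1$, converge to the same mixture of the laws $\mathsf Q^{y,z}$. By Lemma \ref{lem:zero}, both phases at $x_1$ are small with high probability when $x_1$ is small. This proves \eqref{eq:cauchy}.

Since $d$ is complete, \eqref{eq:cauchy} shows that the laws of $\phi_n$ and the measures $\mathsf P^{A,L}$ converge to a common limit, the law of a process $\phi$. It depends only on $\beta$ and $\omega$, because $\mathsf P^{A,L}$ does. The mixtures above have $y,z>0$, so $\phi$ has no zeros.

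Increments of the argument are continuous functionals of a path without zeros. Combining this with the last bound of Lemma \ref{lem:zero}, we get
\begin{equation}\label{eq:polar}
(R_n,\Theta^{(n)})\to(R,\Theta)\quad\text{in law in }C(0,\infty)\times C[0,\infty),\qquad\phi=Re^{i\Theta},\quad\Theta(0)=0 .
\end{equation}
Lemma \ref{lem:zero} and the bound $\E[Nr_NE_N]\le1+Cx$ give $x\phi(x)\to1$ in probability. This proves parts 1 and 2. For later use, the Borel--Cantelli lemma and Lemmas \ref{lem:zero} and \ref{lem:tail} show that almost surely
\begin{equation}\label{eq:as}
\liminf_{x\downarrow0}xR(x)\ge1,\qquad\text{and $(R,\Theta)$ satisfies \eqref{eq:good} on $[L,\infty)$ for all large $L$.}
\end{equation}

\subsection{Zero temperature}

For $\beta=\infty$, the function $u=\phi$ is a locally uniform limit of the minimizers $u^{A,L}$. So it has the properties in part 3. Let $v$ be another function with these properties.

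The quotient $u^{A,L}/v$ cannot have an interior maximum $\mu>1$. Indeed, at such a point $(u^{A,L}-\mu v)''=2\mu(\mu^2-1)v^3>0$. Hence $u\le v$. The same argument on $(0,X)$ compares $v$ with the supersolution $a+1/x+1/(X-x)$, where $a^2\ge X-\omega$. It gives $v\le1/x+C\sqrt{1+x}$.

Now $(v^2(u/v)')'=2uv(u^2-v^2)\le0$. So $u/v$ is a positive concave function of $\int_0^xv^{-2}$, a variable that ranges over $(0,\infty)$. It is therefore nondecreasing. It starts at $1$, and hence $u=v$. \qed

\section{Proof of Theorem \ref{thm:points}}

We use Pr\"ufer phases, as in \cite{KS}. By Skorokhod's theorem we may assume that \eqref{eq:polar} holds almost surely.

\subsection{The limiting phase}

Consider the equation
\begin{equation}\label{eq:phase}
(\psi+\Theta)'=\lambda-2R\sin\psi .
\end{equation}
Let $\psi^\epsilon_\lambda$ be its solution on $[\epsilon,\infty)$ with $\psi^\epsilon_\lambda(\epsilon)=0$. On $(-\pi,\pi)$ the term $-2R\sin\psi$ points towards $0$. Integrating from the last zero of $\psi_\lambda^\epsilon$ gives
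\begin{equation}\label{eq:apriori}
|\psi_\lambda^\epsilon(x)|\le|\lambda|x+2\max_{[0,x]}|\Theta|,
\end{equation}
as long as the right-hand side is below $\pi/2$. The distance between two solutions is nonincreasing while both lie in $(-\pi/2,\pi/2)$. Hence $\psi^\epsilon_\lambda$ converges as $\epsilon\downarrow0$, locally uniformly in $(\lambda,x)$. The limit $\psi_\lambda$ is the unique solution of \eqref{eq:phase} with $\psi_\lambda(0+)=0$. It is continuous and nondecreasing in $\lambda$.

\begin{lemma}\label{lem:index}
Almost surely, for every $\lambda$ there is an $\iota(\lambda)\in\frac12\mathbb Z$ such that $|\psi_\lambda(x)-2\pi\iota(\lambda)|<\pi/4$ for all large $x$. For each $k\in\mathbb Z$ there is exactly one $\lambda_k$ with $\iota(\lambda_k)=k+\frac12$, and $\iota=k$ on $(\lambda_{k-1},\lambda_k)$. These points and intervals cover $\mathbb R$.
\end{lemma}
\begin{proof}
Let $|\lambda|\le\Lambda$. Take $L$ as in \eqref{eq:as} with $c_*\sqrt L\ge2\Lambda+3$. If $\psi_\lambda\in[\pi/8,7\pi/8]+2\pi k$ on an interval $[x,x']\subset[L,\infty)$, then \eqref{eq:good} gives
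\[
\psi_\lambda(x')-\psi_\lambda(x)\le\tfrac1{10}-(x'-x).
\]
So if $\psi_\lambda(x)\le2\pi k+3\pi/4$ at one point $x\ge L$, then eventually $\psi_\lambda\le2\pi k+\pi/8+1/10<2\pi k+\pi/4$. The symmetric statement holds from below. Thus either $\psi_\lambda$ comes within $3\pi/4$ of some $2\pi k$ on $[L,\infty)$, and then $\iota=k$, or it stays within $\pi/4$ of an odd multiple of $\pi$. The same statements show that the sets $\{\iota\le k\}$ and $\{\iota\ge k+1\}$ are open.

The function $\iota$ is nondecreasing. For $\lambda\ge0$ we have $\psi_\lambda(2)\ge\psi_0(1)+\lambda-2\int_1^2R-|\Theta(2)-\Theta(1)|$, which tends to $\infty$ with $\lambda$. An inequality $\psi_\lambda\ge\psi_0+2\pi k$ persists as $x$ increases. So $\iota$ is unbounded above, and likewise below. By connectedness of $\mathbb R$ it takes each value $k+\frac12$.

Suppose it takes this value at $\lambda<\lambda'$. The sine is decreasing near $\pi$, so $(\psi_{\lambda'}-\psi_\lambda)'\ge\lambda'-\lambda$ for all large $x$. This is impossible, as the difference is bounded.
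\end{proof}

\subsection{The spectrum}

Put $\chi=\psi_\lambda+\Theta$, and let $\ell'=R\cos\psi_\lambda$. Substitution shows that $F_\lambda=e^{\ell}(e^{i\chi/2},e^{-i\chi/2})^T$ solves $\cD F=\lambda F$. By \eqref{eq:as}, $|F_\lambda(x)|=O(x^{3/4})$ as $x\downarrow0$.

Two independent solutions have a constant nonzero determinant. So they cannot both be square integrable at $\infty$. Moreover, a solution independent of $F_\lambda$ has size at least $cx^{-3/4}$ near $0$. Both endpoints are therefore in the limit point case. By Weyl's theory \cite{W}, $\cD$ is essentially self-adjoint and its eigenvalues are simple.

For $\lambda=\lambda_k$ we have $\ell'\le-R/\sqrt2$ for large $x$. So $F_\lambda\in L^2$, and $\lambda_k$ is an eigenvalue.

Now let $[\mu-d,\mu+d]\subset(\lambda_{k-1},\lambda_k)$. Restrict $\cD$ to $[\epsilon,X]$, with the self-adjoint boundary conditions $F_1=e^{i\Theta}F_2$ at $\epsilon$ and $F_1=-e^{i\Theta}F_2$ at $X$. The spectrum of the restriction consists of the $\lambda$ with $\psi^\epsilon_\lambda(X)\in\pi+2\pi\mathbb Z$. For $X$ large and then $\epsilon$ small, both values $\psi^\epsilon_{\mu\pm d}(X)$ lie within $\pi/2$ of $2\pi k$. By monotonicity the restriction has no spectrum in $[\mu-d,\mu+d]$. Hence $\|(\cD-\mu)F\|\ge d\|F\|$ for all $F\in C_c^\infty$, and $\mu$ is not in the spectrum of $\cD$.

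\subsection{Convergence of the points}

Take $\varepsilon=1$ and $z=e^{i\theta}$, and define
\[
g_r(\psi)=2\arctan\frac{r\sin\psi}{1+r\cos\psi}.
\]
By \eqref{eq:szego}, the quotients $w_j=z\Phi_{j-1}/\Phi_{j-1}^*$ satisfy $w_1=z$ and $w_{j+1}=z(w_j+\gamma_j)/(1+\bar\gamma_jw_j)$. Therefore $w_j=e^{i(\Psi_j+\Theta_j)}$, where
\begin{equation}\label{eq:dphase}
\Psi_0=0,\qquad\Psi_{j+1}=\Psi_j-g_{r_j}(\Psi_j)+\theta-\delta_{j+1}.
\end{equation}
For $r<1$ the map $\psi\mapsto\psi-g_r(\psi)$ is odd and increasing. So $\Psi_n$ is strictly increasing in $\theta$. The equation $\Phi_n(z)=0$ means that $w_n=-\gamma_n$. Thus the angles, extended periodically, are the solutions $\theta^{(k)}$ of $\Psi_n=(2k+1)\pi$.

Let $\theta=\lambda h$. The function $g_r$ has the sign of $\sin\psi$, so the bound \eqref{eq:apriori} also holds for \eqref{eq:dphase}. On compact subsets of $(0,\infty)$ we have $g_{r_j}(\psi)=2hR_n(jh)\sin\psi+O(h^2)$. By Arzel\`a--Ascoli and the uniqueness for \eqref{eq:phase},
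\begin{equation}\label{eq:phaseconv}
\Psi_{\lceil x/h\rceil}\to\psi_\lambda(x)\qquad\text{for every }x>0 .
\end{equation}

It remains to see that the rest of the chain does not change the count. Suppose that \eqref{eq:good} holds with $c_*\sqrt L\ge2|\lambda|+3$, and that $|\Psi_J-2\pi k|\le\pi/4$ for $J=\lceil L/h\rceil$. We claim that $|\Psi_n-2\pi k|<\pi/2$.

We may take $k=0$. Suppose that $j>J$ is the first index with $|\Psi_j|\ge\pi/2$, say $\Psi_j\ge\pi/2$. Let $i\in[J,j)$ be the last index with $\Psi_i\le\pi/4$. On $[\pi/4,\pi/2]$ we have $g_r\ge r/2$. By monotonicity, also $\Psi_i-g_{r_i}(\Psi_i)\le\pi/4-r_i/2$. Summing \eqref{eq:dphase} gives
\[
\Psi_j\le\tfrac\pi4+\tfrac1{10}+(j-i)h\big(|\lambda|+\tfrac1{10}-\tfrac12c_*\sqrt L\big)<\tfrac\pi2,
\]
a contradiction. This proves the claim.

For all but countably many $\lambda$, almost surely $\iota(\lambda)\in\mathbb Z$. Fix such a $\lambda$. Let $n\to\infty$ and then $L\to\infty$ in \eqref{eq:phaseconv}, Lemma \ref{lem:tail} and the claim. We find that
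\[
\theta^{(\iota(\lambda)-1)}<\lambda h<\theta^{(\iota(\lambda))}
\]
with probability tending to one. Hence $\theta^{(k)}/h\to\lambda_k$ in probability for every $k$. Since $hn^{1/3}\to1$, the theorem follows. \qed

\section{Proof of Theorem \ref{thm:univ}}

In this section $b$ is fixed. For a real distribution $Y$ on the circle put $Y_k=\int e^{ik\theta}dY$ and
\[
\cE(Y,Y')=\sum_{k\ge1}\frac{\Re Y_k\bar Y'_k}{k},\qquad\cE(Y)=\cE(Y,Y),\qquad\|Y\|_s^2=\sum_{k\ge1}k^{2s}|Y_k|^2 .
\]
Let $\nu$ be a smooth function with integral $n$. As in \cite{CK}, it may take negative values. Put $Y=\sum\delta_{\theta_j}-\nu$ and
\[
\cE^*(Y)=-\iint_{x\ne y}\log|e^{ix}-e^{iy}|\,dY\,dY,\qquad d\PP_\nu=\cZ(\nu)^{-1}e^{-b\cE^*(Y)}\,d\theta .
\]
The ensemble \eqref{eq:gas} is $\PP_\nu$ with $\nu=t\rho_V+(n-t)/2\pi$. For $V=\cos$ we write $\rho_0=(1-\cos\theta)/2\pi$, $\nu_t=(n-t\cos\theta)/2\pi$ and $\PP_t=\PP_{\nu_t}$.

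We use two exact identities. First, if $g$ has mean zero, then
\begin{equation}\label{eq:tilt}
d\PP_{\nu+g}\propto e^{2b\cE(Y,g)}d\PP_\nu,\qquad\E_\nu e^{2b\cE(Y,g)}=e^{b\cE(g)}\cZ(\nu+g)/\cZ(\nu).
\end{equation}
Second, let $\zeta$ be an orientation preserving diffeomorphism of the circle, and suppose that $\zeta^*\nu:=(\nu\circ\zeta)\zeta'=\tilde\nu+f$ with $\int f=0$. Put
\[
Q_\zeta(Y)=\iint\log\Big|\frac{e^{i\zeta(x)}-e^{i\zeta(y)}}{e^{ix}-e^{iy}}\Big|\,dY\,dY,
\]
where the kernel equals $\log\zeta'$ on the diagonal. Substitute $\theta_j=\zeta(x_j)$, and let $Y=\sum\delta_{x_j}-\tilde\nu$. Under $\PP_\nu$ the $x_j$ then have law proportional to $e^{\Xi}d\PP_{\tilde\nu}$, and
\begin{gather}
\Xi=bQ_\zeta(Y-f)+2b\cE(Y,f)-b\cE(f)+(1-b)\int\log\zeta'\,dY,\label{eq:Xi}\\
\cZ(\nu)=\cZ(\tilde\nu)\,e^{(1-b)\int\tilde\nu\log\zeta'}\,\E_{\tilde\nu}e^{\Xi}.\label{eq:Z}
\end{gather}
We will show that the weight $e^\Xi$ is uniformly integrable and asymptotically independent of the local process.

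\subsection{Two estimates}

\begin{lemma}\label{lem:crude}
Let $\rho\ge0$ be a smooth probability density, and let $\nu=n\rho+g$ with $\|g\|_1\le n$. Then
$\log\E_\nu\exp\big(\tfrac b4\|Y\|_{-2}^2\big)\le C(n+\cE(g))$.
\end{lemma}
\begin{proof}
With $s=1-1/n$ we have $-\log|1-e^{ix}|\ge-\log|1-se^{ix}|+\frac12\log s$. Apply this to each pair of points. Using $(1-s^k)/k\le1/n$ and $\sum|\nu_k|\le Cn$, we get
\[
\cE^*(Y)\ge\sum_{k\ge1}\frac{s^k}{k}|Y_k|^2-n\log n-Cn\ge\tfrac14\|Y\|_{-2}^2-n\log n-Cn .
\]
It remains to bound $\cZ(\nu)$ from below. Cut the circle into arcs $I_j$ of $\rho$-mass $1/n$. Sample the $\theta_j$ independently, with densities $n\rho1_{I_j}$. The mean of $\cE^*(Y)$ is $\cE(g)$ minus the self-energies of these densities. So it is at most $\cE(g)+\sum\log|I_j|\le\cE(g)+n\log(2\pi/n)$. Summing over the $n!$ orderings and applying Jensen's inequality,
\[
\log\cZ(\nu)\ge\log n!-n\log(n\max\rho)-b\cE(g)-bn\log(2\pi/n)\ge bn\log n-Cn-b\cE(g).\qedhere
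\]
\end{proof}

The next lemma controls the statistic $\sum\cos\theta_j$, which changes of variables do not reach. Its proof uses an averaged form of the invariant of the McMillan map \cite{Mc}, the autonomous version of \eqref{eq:dPII}.

\begin{lemma}\label{lem:free}
For $|t-n|\le n^{2/3}$ we have $\big|\frac d{dt}\log\cZ(\nu_t)\big|\le C\big(1+(t-n)^2/n\big)$.
\end{lemma}
\begin{proof}
For the full chain with $\varepsilon=1$, put $s_j=r_j^2$, $S_j=\E s_j$ and
\[
B_j=\E\Re\gamma_j\bar\gamma_{j-1},\qquad D_j=\E|\gamma_j-\gamma_{j-1}|^2,\qquad P_j=\E(1-s_j)(1-s_{j-1}).
\]
Take $G=(1-s_j)(\bar\gamma_{j+1}-\bar\gamma_{j-1})$ in \eqref{eq:ibp}. The real part reads $P_j-P_{j+1}=\frac{2(n-j)}t(B_{j+1}-B_j)$ for $1\le j<n$. Since $P_1=0$, summation gives
\begin{equation}\label{eq:cons}
\frac{2n}tB_1=P_J+\frac{2(n-J)}tB_J+\frac2t\sum_{j=1}^JB_j,\qquad1\le J\le n .
\end{equation}
For $J=n$ this says $\sum B_j=nB_1$. As $\cE(\nu_t)=t^2/4$, the derivative in the lemma equals $b(nB_1-t/2)$.

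Put $\Delta=n^{-1/2}+|t-n|/n$ and $N=\lfloor n^{1/4}\rfloor$. It suffices to show that $|2nB_1/t-1|\le C\Delta^2$. We have $P_J+2B_J=1-D_J+\E s_Js_{J-1}$ and $2|B_j|\le S_j+S_{j-1}$. So for $J\le2N$, \eqref{eq:cons} gives
\begin{equation}\label{eq:B1}
\Big|\frac{2n}tB_1-1\Big|\le C\Big(\Delta^2+D_J+\E s_J^2+\E s_{J-1}^2+\frac1n\sum_{j=0}^{2N}S_j\Big).
\end{equation}

Next take $G=\bar\gamma_j$ in \eqref{eq:ibp}. Using $s/(1-s)\ge s+s^2$, we get
\[
D_j+D_{j+1}+4\tau_j\E s_j^2\le S_{j+1}-2S_j+S_{j-1}+4(1-\tau_j)S_j+4/K .
\]
For $1\le j\le3N$ we have $|1-\tau_j|\le C\Delta$. Together with $S_j^2\le\E s_j^2$, this gives
\[
D_j+\E s_j^2\le S_{j+1}-2S_j+S_{j-1}+C\Delta^2 .
\]
Let $1\le M\le N$. Multiply by $w_j=\chi(j/M)^4$, where $\chi\ge0$ is smooth, equal to $1$ on $[\frac12,2]$ and supported in $[\frac14,3]$, and sum by parts. The second difference of $w$ is at most $CM^{-2}w_j^{1/2}+CM^{-4}$. So its product with $S_j$ is at most $\frac12w_j\E s_j^2+CM^{-4}$. We conclude that
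\[
\frac1M\sum_{M/2\le j\le2M}(D_j+\E s_j^2)\le C(M^{-4}+\Delta^2).
\]
Summing over dyadic scales gives $\sum_{j\le2N}S_j\le C(1+N\Delta)\le C$. Finally, average \eqref{eq:B1} over $N<J\le2N$ and take $M=N$.
\end{proof}

\subsection{Small perturbations}

From now on $|t-n|\le Cn^{1/3}$. Let $g$ have mean zero, and suppose that $\Gamma=\|g\|_7\le n^{3/5}$. Define
\begin{equation}\label{eq:small}
t'=t-2\pi g(0),\qquad\xi(\theta)=-\frac1{\rho_0(\theta)}\int_0^\theta\big(g(x)-g(0)\cos x\big)dx,\qquad\zeta=\mathrm{id}+\xi/n .
\end{equation}
The integral is periodic and vanishes to second order at $0$. Hence $\|\xi\|_{C^s}\le C_s\|g\|_{C^{s+1}}$, and $\zeta$ is a diffeomorphism for large $n$. By construction $\nu_t+g+(\rho_0\xi)'=\nu_{t'}$. Taylor's formula therefore gives
\begin{equation}\label{eq:rest}
\zeta^*(\nu_t+g)=\nu_{t'}+f,\qquad\|f\|_{C^s}\le\frac{C_s}n\|g\|_{C^{s+2}}\big(\|g\|_{C^{s+2}}+n^{1/3}\big).
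\end{equation}
Here we use $s=1$ in general, and all $s$ when $g$ is a fixed smooth function or a bounded multiple of $n^{1/3}$ times one.

The kernel of $Q_\zeta$ has $C^4$ norm at most $C\Gamma/n$. So \eqref{eq:Xi} satisfies
\[
|\Xi|\le C\frac\Gamma n\big(\|Y\|_{-2}^2+\Gamma^2+n^{2/3}\big).
\]
By Lemma \ref{lem:crude} and Jensen's inequality, $\log\E_{t'}e^{2|\Xi|}\le C(\Gamma+\Gamma^3/n)$. Also $|\int\nu_{t'}\log\zeta'|\le C\Gamma$. Inserting these bounds and Lemma \ref{lem:free} into \eqref{eq:Z} and \eqref{eq:tilt}, we obtain
\begin{equation}\label{eq:laplace}
\log\E_te^{2b\cE(Y,g)}\le b\cE(g)+C\Gamma+C\Gamma^3/n .
\end{equation}

Let $\Omega$ be the event $\|Y\|_{-2}\le n^{11/20}$. By Lemma \ref{lem:crude}, $\PP_t(\Omega)\to1$.

\begin{lemma}\label{lem:UI}
Let $\mathcal Q(Y)=\sum_{k\ge1}q_k|Y_k|^2/k$, where $q_k\ge0$, $\sup q_k<1$ and $q_k=O(k^{-19})$. Then $\E_t[e^{b\mathcal Q(Y)}1_\Omega]\le C$.
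\end{lemma}
\begin{proof}
Let $g$ be a random real function of mean zero. Its coefficients $g_k$, $k\ge1$, are independent centered circular complex Gaussians with $\E|g_k|^2=kq_k/b$. Then $e^{b\mathcal Q(Y)}=\E_ge^{2b\cE(Y,g)}$. Reweighting by $e^{2b\cE(Y,g)}$ shifts $g_k$ by $q_kY_k$. On $\Omega$ this shift has $\|\cdot\|_7$ norm $O(n^{11/20})$. So on $\Omega$, for large $n$,
\[
e^{b\mathcal Q(Y)}\le2\,\E_g\big[e^{2b\cE(Y,g)}1_{\Gamma\le n^{3/5}}\big].
\]
Now apply \eqref{eq:laplace}. For any $\eta>0$ and large $n$, the expectation in the lemma is at most
\[
C_\eta\,\E_ge^{b\cE(g)+\eta\Gamma^2}=C_\eta\prod_{k\ge1}\big(1-q_k-\eta k^{15}q_k/b\big)^{-1}.
\]
This is finite for small $\eta$.
\end{proof}

In particular $\|Y\|_{-10}$ is tight, so $Y$ is tight in the Sobolev space $H^{-11}$. Write $\Pi_n$ for the point process rescaled by $n^{1/3}$.

\begin{lemma}\label{lem:indep}
Assume \eqref{eq:scaling}. In every subsequential limit $(\Pi,Y^\infty)$ of $(\Pi_n,Y)$ under $\PP_t$, the two components are independent.
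\end{lemma}
\begin{proof}
Fix a trigonometric polynomial $g$ of mean zero, and apply \eqref{eq:small}. Then $t'-t=O(1)$ and $\zeta-\mathrm{id}=O(1/n)$. As $g$ is smooth, $|\Xi|\le C(\|Y\|_{-10}^2+n^{2/3})/n$. This tends to $0$ in probability under $\PP_{t'}$, and $e^\Xi$ is bounded in $L^2$. So the law of the $x_j$ and $\PP_{t'}$ are at vanishing total variation distance. By Theorem \ref{thm:points}, $\Pi_n$ has the same limit under $\PP_{\nu_t+g}$ as under $\PP_t$.

The weights in \eqref{eq:tilt} are uniformly integrable by \eqref{eq:laplace}. Hence, for bounded continuous $F$,
\[
\E\big[F(\Pi)e^{2b\cE(Y^\infty,g)}\big]=\E F(\Pi)\;\E e^{2b\cE(Y^\infty,g)} .
\]
Uniqueness of Laplace transforms gives the claim.
\end{proof}

\subsection{End of the proof}

Define $\zeta_0$ by $\int_0^{\zeta_0(x)}\rho_V=\int_0^x\rho_0$. Both primitives are cubes of smooth local diffeomorphisms at $0$. So $\zeta_0$ is a smooth diffeomorphism of the circle, and $\zeta_0'(0)=\alpha$. For $\nu=t\rho_V+(n-t)/2\pi$ we have
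\[
\zeta_0^*\nu=\nu_n+g,\qquad g=(n-t)\big(\zeta_0'/2\pi-\rho_0\big).
\]
Apply \eqref{eq:small} to $\nu_n+g$. This gives $t'=n-\alpha(n-t)$ and a map $\zeta_1=\mathrm{id}+O(n^{-2/3})$. With $\zeta=\zeta_0\circ\zeta_1$ we get $\zeta^*\nu=\nu_{t'}+f$, where $f=O(n^{-1/3})$ by \eqref{eq:rest}. Both estimates hold in every $C^s$ norm.

Thus the points $x_j=\zeta^{-1}(\theta_j)$ have law proportional to $e^{\Xi}d\PP_{t'}$, where
\[
\Xi=\Xi_0(Y)+o(1)\big(1+\|Y\|_{-11}^2\big),\qquad\Xi_0(Y)=bQ_{\zeta_0}(Y)+(1-b)\int\log\zeta_0'\,dY .
\]
The functional $\Xi_0$ is continuous on $H^{-11}$. The event $\Omega$ has probability tending to one under this law as well. This follows from Lemma \ref{lem:crude} for $\PP_\nu$, since pull-back by $\zeta$ is uniformly bounded on $H^{-2}$.

We now check uniform integrability. Pull-back by $\zeta_0$ is bounded on $H^{-1/2}$. So there is a $\delta\in(0,1)$ such that, for all smooth $Y$ of mass zero,
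\[
Q_{\zeta_0}(Y)=\cE(Y)-\cE((\zeta_0)_*Y)\le(1-\delta)\cE(Y).
\]
Split a general $Y$ into its modes $k\le M$ and $k>M$. Since the kernel is smooth,
\[
Q_{\zeta_0}(Y)\le(1-\delta)\sum_{k\le M}\frac{|Y_k|^2}k+\frac CM\|Y\|_{-10}^2 .
\]
For $M$ large, $\delta'>0$ small and $n$ large, it follows that $(1+\delta')\Xi\le b\mathcal Q(Y)+C$, with $\mathcal Q$ as in Lemma \ref{lem:UI}. So $e^\Xi1_\Omega$ is uniformly integrable under $\PP_{t'}$.

Let $\Pi_n=\sum\delta_{n^{1/3}x_j}$, and let $F$ be bounded and continuous. Along any subsequence as in Lemma \ref{lem:indep},
\[
\E_\nu F(\Pi_n)=\frac{\E_{t'}[F(\Pi_n)e^\Xi1_\Omega]}{\E_{t'}[e^\Xi1_\Omega]}+o(1)\longrightarrow\frac{\E[F(\Pi)e^{\Xi_0(Y^\infty)}]}{\E e^{\Xi_0(Y^\infty)}}=\E F(\Pi).
\]
Since $(n-t')/n^{1/3}\to\alpha\omega$, Theorem \ref{thm:points} identifies $\Pi$ as the spectrum of $\cD_{\beta,\alpha\omega}$. Finally, $\theta_j=\alpha x_j+O(x_j^2+n^{-2/3})$, and the theorem follows. \qed

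\begin{thebibliography}{99}\small
\bibitem{BDJ} J. Baik, P. Deift and K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, J. Amer. Math. Soc. 12 (1999).
\bibitem{BFG} F. Bekerman, A. Figalli and A. Guionnet, Transport maps for $\beta$-matrix models and universality, Comm. Math. Phys. 338 (2015).
\bibitem{BLS} F. Bekerman, T. Lebl\'e and S. Serfaty, CLT for fluctuations of $\beta$-ensembles with general potential, Electron. J. Probab. 23 (2018).
\bibitem{BCN} H. Berestycki, L. Caffarelli and L. Nirenberg, Further qualitative properties for elliptic equations in unbounded domains, Ann. Scuola Norm. Sup. Pisa 25 (1997).
\bibitem{BI} P. Bleher and A. Its, Double scaling limit in the random matrix model: the Riemann--Hilbert approach, Comm. Pure Appl. Math. 56 (2003).
\bibitem{BH} P. Bourgade and J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
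\bibitem{CK} T. Claeys and A. B. J. Kuijlaars, Universality of the double scaling limit in random matrix models, Comm. Pure Appl. Math. 59 (2006).
\bibitem{DZ} A. Dembo and O. Zeitouni, Large Deviations Techniques and Applications, 2nd ed., Springer, 1998.
\bibitem{DH} M. Duits and D. Holcomb, A double scaling limit for the d-PII equation with boundary conditions, arXiv:2304.02918.
\bibitem{KR} S. Karlin and Y. Rinott, Classes of orderings of measures and related correlation inequalities I, J. Multivariate Anal. 10 (1980).
\bibitem{KN} R. Killip and I. Nenciu, Matrix models for circular ensembles, Int. Math. Res. Not. (2004), arXiv:math/0410034.
\bibitem{KS} R. Killip and M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles, Duke Math. J. 146 (2009).
\bibitem{KRV} M. Krishnapur, B. Rider and B. Vir\'ag, Universality of the stochastic Airy operator, Comm. Pure Appl. Math. 69 (2016).
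\bibitem{Kw} H.-G. Kwak, Operator limits of random matrices: edge universality and sharp approximations, arXiv:2610.35808.
\bibitem{Mc} E. M. McMillan, A problem in the stability of periodic systems, in Topics in Modern Physics, Colorado Associated University Press, 1971.
\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag, Beta ensembles, stochastic Airy spectrum, and a diffusion, J. Amer. Math. Soc. 24 (2011).
\bibitem{Sh} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, J. Math. Phys. 55 (2014).
\bibitem{VV} B. Valk\'o and B. Vir\'ag, The $\mathrm{Sine}_\beta$ operator, Invent. Math. 209 (2017).
\bibitem{W} J. Weidmann, Spectral Theory of Ordinary Differential Operators, Lecture Notes in Math. 1258, Springer, 1987.
\end{thebibliography}

\end{document}
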